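# Conformal spheres that bound no Poincaré–Einstein manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed manifold of dimension $n\ge 8$ carries a nonempty open set of conformal classes that are not the conformal infinity of any Poincaré–Einstein manifold, whatever its topology. The obstruction is supported in a ball. It occurs in every path component of the space of Yamabe-positive classes, including the component of the round class on $S^n$. In every dimension $n\ge3$ we also give explicit null-cobordant examples of positive scalar curvature, such as $\mathbb{RP}^2\times S^1$ with a long circle. This answers a question of Gursky, Han and Stolz in the negative.

## 1. Introduction

Let $n\ge3$. A *Poincaré–Einstein* (PE) manifold is the interior $X$ of a compact connected smooth $(n+1)$-manifold with boundary, with a smooth metric $g$ such that $\mathrm{Ric}_g=-ng$ and $\rho^2g$ extends to a $C^2$ metric for a boundary defining function $\rho$. The induced conformal class on $\partial X$, always assumed smooth, is the *conformal infinity*.

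We call a closed connected conformal manifold *unfillable* if it is not a component of the conformal infinity of any PE manifold. We do not assume that $X$ is orientable or spin, or that $\partial X$ is connected.

The renormalized volume and the renormalized curvature integrals of Albin [Al] are invariants of a filling. In the AdS/CFT correspondence one prescribes the conformal infinity and sums over fillings of all topologies [W]. The basic question is whether a filling exists.

### Previous results

*Existence.* Graham and Lee [GrL] filled all classes near the round one. The recent preprints of Loren [L] and Mazurowski–Wang–Yao–Zhou [MWYZ], building on Chang–Ge [CG], fill Yamabe-positive classes on $S^3$ by continuation from the round class.

*Obstructions.* Witten and Yau [WY] showed that a Yamabe-positive conformal infinity is connected and constrains $\pi_1(X)$. This excludes no class on a sphere.

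Gursky and Han [GH] found Yamabe-positive classes on $S^{4k-1}$, $k\ge2$, with no filling *on the ball*. Gursky, Han and Stolz [GHS] extended this to a *given spin manifold* $X^{4k}$. Their index obstruction is constant on components of the space of Yamabe-positive classes, and they showed that it can always be removed by changing $X$.

They then asked whether every Yamabe-positive class on a null-cobordant manifold has a filling on *some* $X$ [GHS, §1]. See also [Y, §5.10].

### New results

Open sets of metrics and conformal classes refer to the $C^2$ topology.

**Theorem A.** *Let $n\ge8$.*

1. *There is a nonempty open set $\mathcal U$ of metrics on the closed $n$-ball such that every closed connected conformal $n$-manifold containing a conformal copy of a member of $\mathcal U$ is unfillable. In particular, any conformal class can be made unfillable by a change inside an arbitrarily small ball.*
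2. *On any closed connected $n$-manifold, every path component of the space of Yamabe-positive classes contains a nonempty open set of unfillable classes. This includes the component of the round class on $S^n$.*

**Theorem B.** *Let $(F,h_F)$ be a closed connected manifold of positive scalar curvature that does not bound a compact manifold. Let $(Y,h_Y)$ be closed, connected and of positive dimension. For all large $R$, the class of $h_F+R^2h_Y$ on $F\times Y$, and every nearby class, is unfillable.*

*Also, for every closed connected 4-manifold $M$, there is a nonempty open set of unfillable classes on $M\#\mathbb{CP}^2$. They can be taken Yamabe-positive if $M$ admits positive scalar curvature.*

For example, $\mathbb{RP}^2\times S^{n-2}(R)$ for $n\ge3$ and $\mathbb{CP}^2\times S^{n-4}(R)$ for $n\ge5$ are unfillable when $R$ is large. They are homogeneous, null-cobordant and of positive scalar curvature. For small $R$, the manifold $\mathbb{RP}^2\times S^1(R)$ is filled by a quotient of AdS–Schwarzschild, so fillability depends on the conformal class.

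**Theorem C.** *For every $n\ge5$ there is a nonempty open set of classes on $S^n$ any filling of which has $p_1(X)\ne0$ in $H^4(X;\mathbb Z)$. In particular, these classes have no filling on the ball. For $n\ge6$ they can be taken Yamabe-positive.*

All three follow from one structure theorem. Let $(N^n,h)$ be closed and connected, with positive scalar curvature. Call a closed set $Z\subset N$ *thin* if
$$\mathrm{Vol}\{d(\cdot,Z)<\delta\}=O(\delta^{4n/(n+2)}).$$
The empty set is thin. So is a closed submanifold, or a subcomplex of a smooth triangulation, of codimension at least 4. Codimension 3 suffices if $n\le6$.

Put $N_\varepsilon=\{d(\cdot,Z)>\varepsilon\}$. An *$\varepsilon$-model* of $(N,h,Z)$ is a PE manifold $X$, with a representative $\hat h$ of its conformal infinity and an open embedding $N_\varepsilon\subset\partial X$, such that
$$\|\hat h-h\|_{C^2(N_\varepsilon)}\le\varepsilon .$$
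Nothing is assumed about the rest of $\partial X$.

**Theorem D (cutting theorem).** *Let $Z$ be thin.*

1. *For all sufficiently small $\varepsilon$, every $\varepsilon$-model contains a compact smooth domain $W$ whose boundary is diffeomorphic to $N$.*
2. *Let $F$ and $Y$ be closed connected Riemannian manifolds, with $F$ of positive scalar curvature. There is $R_0$ such that, if $(N,h)=(F\times Y,h_F+R^2h_Y)$ with $R\ge R_0$, then for small $\varepsilon$ we can also arrange that the projection $\partial W\cong N\to Y$ extends continuously over $W$.*

The point is that $N$ need not be a boundary component. For instance, $\mathbb{HP}^2\setminus\mathbb{HP}^1$ is a ball and can be placed inside $S^8$. A filling would then contain a null-cobordism of $\mathbb{HP}^2$, and none exists.

### Method

Each $p\in X$ determines a subsolution $u_p$ of the Yamabe equation on $\partial X$, with volume at most that of the round sphere. In integrated form this is due to Dutta–Javaheri [DJ] and Li–Qing–Shi [LQS]. For $n=3$, the local inequality and its combination with the sharp Sobolev inequality are developed in [CG, L, MWYZ]. We prove what we need in all dimensions.

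Our new step is to study the whole map $p\mapsto u_p$. Thin sets are removable for these subsolutions, so in the limit $\varepsilon\to0$ they live on all of $N$. The points $p$ for which $u_p$ concentrates at a fixed small scale then form a copy of $N$ inside $X$.

**Notation.** Put $\omega=\mathrm{Vol}(S^n)$, $c_n=n(n-2)/4$ and $Q=\frac{n-2}{4(n-1)}\mathrm{Scal}$. A *subsolution* on a Riemannian $n$-manifold is a function $u\ge0$ such that $\varphi=u^{(n-2)/2}$ lies in $H^1_{\rm loc}$ and satisfies, weakly,
$$-\Delta\varphi+Q\varphi\le c_nu^2\varphi .$$
Its *mass* is $\int u^n$. Both notions are invariant under $(h,u)\mapsto(\rho^{-2}h,\rho u)$ for constants $\rho>0$. Suprema of measurable functions are essential suprema.

For $o=(\xi,t)$ in the hyperbolic upper half-space $\mathbb H=\mathbb R^n\times(0,\infty)$, the *bubble*
$$U_o(y)=\frac{2t}{t^2+|y-\xi|^2}$$
has mass $\omega$ on $\mathbb R^n$. As a function of $o$, $-\log U_o(y)$ is a Busemann function. Hence
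$$\sup_y|\log (U_o/U_{o'})|=d_{\mathbb H}(o,o').\tag{1.1}$$

## 2. The boundary function of a point

Fix a PE manifold $X$ and a representative $\hat h$. By boundary regularity [CDLS, Theorem A] and the Fefferman–Graham expansion [FG], there is a collar $(0,x_0]\times\partial X$ on which
$$g=x^{-2}(dx^2+\hat h_x).$$
Here $\hat h_x\to\hat h$ smoothly as $x\to0$, $\partial_x\hat h_x=O(x)$, and
$$\ell:=\tfrac12\mathrm{tr}(\hat h_x^{-1}\partial_x\hat h_x)=-Jx+o(x),\qquad J=\frac{\mathrm{Scal}_{\hat h}}{2(n-1)}.$$
The width $x_0$ and the error terms depend on $X$. We never assume that they are uniform.

**Proposition 2.1.** *For $p\in X$, the limit*
$$u_p(y)=\lim_{z\to y}\frac{2e^{-d(p,z)}}{x(z)},\qquad y\in\partial X,$$
*exists and is a positive Lipschitz function. It has the following properties.*

**(a)** $e^{-d(p,q)}u_p\le u_q\le e^{d(p,q)}u_p$.

**(b)** *For each $y$ there is a unit-speed ray $\gamma$ from $p$ converging to $y$, and $u_{\gamma(s)}(y)=e^su_p(y)$.*

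**(c)** *After shrinking $x_0$, we have $u_p\le2/x_0$ for $p$ outside the collar. For $p=(x_p,y_p)$ in the collar, with $D=d_{\hat h}(y_p,y)$,*
$$\frac2{x_p}e^{-1.1D/x_p}\le u_p(y)\le\frac{2x_p}{\max\{x_p,\min(x_0,D/13)\}^2}.$$

**(d)** *For every $s>0$,*
$$\int_{\partial X}u_p^n\le\frac{\mathrm{Vol}\,B(p,s)}{\int_0^s\sinh^n}\le\omega .$$

**(e)** *Let $d=d(p,q)$ and $\eta>0$. Let $\Theta$ be the set of unit vectors $\theta\in T_pX$ with $d(\exp_p(d\theta),q)\le\eta$, and let $|\Theta|$ be its spherical measure. Then*
$$\int_{\{u_q<e^{d-\eta}u_p\}}u_p^n\le\omega-|\Theta| .$$

**(f)** *$u_p$ is a subsolution on $(\partial X,\hat h)$.*

*Proof.* In the collar, $\mathrm{Hess}(-\log x)=(1+O(x^2))(g-x^{-2}dx^2)$. Along a unit-speed geodesic put $w=-(\log x)'$. Either the geodesic is vertical, or $w=\tanh\tau$ with $\tau'=1+O(x^2)$. Shrink $x_0$ so that $\tau'\ge1/2$ and $\hat h_x$ is $1.1$-bilipschitz to $\hat h$.

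*Existence, (a) and (b).* Choose $x_1$ so that $p\notin\{x\le x_1\}$. Consider a minimizing geodesic from $p$ to a point with $x<x_1$, parametrized from its last crossing of $\{x=x_1\}$. Then $w\ge\tanh(s/2)$, so $x$ is comparable to $e^{-s}$. It follows that $\tau\ge s-C$ and $1-w^2\le Cx^2$.

Thus $\beta=d(p,\cdot)+\log x$ satisfies, almost everywhere,
$$|\nabla_y\beta|_{\hat h}\le C,\qquad 0\le\partial_x\beta=(1-w)/x\le Cx .$$
So $\beta$ is Lipschitz up to $x=0$, and $u_p=2e^{-\beta(0,\cdot)}$. The triangle inequality gives (a).

Along these geodesics $|y'|_{\hat h}\le Cx^2$. Hence minimizing segments from $p$ to $(x,y)$ subconverge, as $x\to0$, to a ray that converges to $y$. Taking $z$ on this ray in the definition gives (b).

*(c).* For the lower bound, travel horizontally at height $x_p$ and then vertically.

For the upper bounds, a geodesic in the collar with maximal height $x_*$ has horizontal $\hat h$-length at most $2x_*\int\mathrm{sech}\,\tau\,ds\le4\pi x_*$. So a minimizing geodesic from $p$ to $(x,y)$ reaches the height $H=\max\{x_p,\min(x_0,D/13)\}$. Its length is therefore at least $\log(H/x_p)+\log(H/x)$. If $p$ is outside the collar, its length is at least $\log(x_0/x)$.

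*(d) and (e).* In the collar, $B(p,T)=\{x>e^{\beta-T}\}$ and $dv_g=x^{-n-1}dx\,dv_{\hat h_x}$. Also $\int_0^T\sinh^n\sim e^{nT}/(n2^n)$. Therefore, as measures on $\overline X$,
$$\frac{1_{B(p,T)}\,dv_g}{\int_0^T\sinh^n}\rightharpoonup u_p^n\,dv_{\hat h}\qquad(T\to\infty).\tag{2.1}$$
Bishop–Gromov comparison gives (d).

The function $d(q,\cdot)-d(p,\cdot)$ extends continuously to $\overline X$, with boundary value $\log(u_p/u_q)$. Let $O$ be the open set where it exceeds $\eta-d$. A minimizing geodesic from $p$ of length at least $d$, with direction in $\Theta$, ends outside $O$. Jacobian comparison in polar coordinates gives
$$\mathrm{Vol}(O\cap B(p,T))\le\mathrm{Vol}\,B(p,d)+(\omega-|\Theta|)\int_0^T\sinh^n .$$
Now (2.1) gives (e).

*(f).* Put $G=x\cosh d(p,\cdot)$ and $G_0=1/u_p$. Then $G$ has boundary value $G_0$, and $G(x,y)\ge G_0(y)$ since $\partial_x\beta\ge0$. We claim that whenever a smooth $\psi$ touches $G_0$ strictly from below at $y_0$,
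$$\Delta\psi+J\psi\le n\,\frac{1+|\nabla\psi|^2}{2\psi}\quad\text{at }y_0.\tag{2.2}$$
If not, choose $\lambda>0$ and a small closed ball $K$ about $y_0$ on which $\psi>0$ and
$$\frac{1+|\nabla\psi|^2}{2\psi}<\lambda<\frac{\Delta\psi+J\psi}{n}.$$
On $(0,\delta]\times K$ set $\Psi=\psi+\frac\lambda2(x^2-\delta^{-n}x^{n+2})$. For small $\delta$,
$$\begin{aligned}(\Delta_g-n-1)(\Psi/x)&=x\Psi_{xx}-(n+1)\Psi_x+\ell(x\Psi_x-\Psi)+x\Delta_{\hat h_x}\Psi\\&=x\,(-n\lambda+J\psi+\Delta\psi+o(1))>0 .\end{aligned}$$
For small $\delta$ we also have $G\ge\Psi$ on the top and the sides of this cylinder, and $(G-\Psi)/x\ge-\lambda x/2$ throughout. Laplacian comparison gives $(\Delta_g-n-1)\cosh d(p,\cdot)\le0$ in the barrier sense. Hence $(G-\Psi)/x$ has no negative interior minimum, and $G\ge\Psi$ on the cylinder.

On the other hand,
$$|\nabla(\Psi/x)|_g^2-(\Psi/x)^2+1=\Psi_x^2-2\Psi\Psi_x/x+|\nabla_y\Psi|^2_{\hat h_x}+1 .$$
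At $(0,y_0)$ this tends to $1+|\nabla\psi|^2-2\lambda\psi<0$. So $|\nabla\,\mathrm{arcosh}(\Psi/x)|_g<1$ near that point. Along a ray from $p$ to $y_0$, the function $d(p,\cdot)-\mathrm{arcosh}(\Psi/x)$ is thus eventually strictly increasing, and it tends to $0$. So it is eventually negative, which means $G<\Psi$. This contradiction proves (2.2).

For $\varphi=G_0^{-(n-2)/2}$, inequality (2.2) says that $-\Delta\varphi\le(c_nu_p^2-Q)\varphi$ in the viscosity sense. The right side is Lipschitz. Subtracting a local $C^2$ solution of the corresponding Poisson equation leaves a subharmonic function. So the inequality holds weakly. ∎

## 3. Subsolutions of mass at most $\omega$

Testing against $\chi^2\varphi$, for a compactly supported Lipschitz function $\chi$, gives
$$\int|\nabla(\chi\varphi)|^2+\int(Q-c_nu^2)\chi^2\varphi^2\le\int|\nabla\chi|^2\varphi^2 .\tag{3.1}$$
We use two standard facts.

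*Compactness.* Take subsolutions of bounded mass for metrics converging in $C^2_{\rm loc}$. By (3.1) and Rellich's theorem, a subsequence converges almost everywhere. The terms $u^2\varphi$ are bounded in $L^{2n/(n+2)}$, so they converge in $L^1_{\rm loc}$. Hence the limit is a subsolution. Mass is lower semicontinuous by Fatou's lemma.

*The small-mass estimate.* There are $\epsilon_0,C_0>0$, depending only on the local geometry, such that for $\rho\le1$,
$$\int_{B_\rho}u^n\le\epsilon_0\quad\Longrightarrow\quad\sup_{B_{\rho/2}}\varphi\le C_0\,\rho^{-n}\int_{B_\rho}\varphi .\tag{3.2}$$
Indeed, the potential $c_nu^2$ is small in $L^{n/2}$, which gives higher integrability of $\varphi$. The potential is then bounded in some $L^q$ with $q>n/2$, and Moser's estimate applies; see [HL, Chapter 4].

**Lemma 3.1.** *A nonzero subsolution on $\mathbb R^n$ of mass $m\le\omega$ is a bubble.*

*Proof.* Use standard cutoffs on large balls in (3.1). By Hölder's inequality the right side tends to zero, so $\int|\nabla\varphi|^2\le c_nm$. The sharp Sobolev inequality of Aubin and Talenti gives
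$$c_n\omega^{2/n}m^{(n-2)/n}\le\int|\nabla\varphi|^2 .$$
Hence $m=\omega$ and equality holds. By the equality case, $u$ is a multiple of a bubble. The multiple is 1 because $m=\omega$. ∎

Given functions $u_i$, points $z_i$ and scales $\rho_i\to0$, the *blow-up at $(z_i,\rho_i)$* is
$$\tilde u_i(y)=\rho_i\,u_i(\exp_{z_i}(\rho_iy)),\qquad y\in\mathbb R^n .$$
Convergence of blow-ups means local convergence in measure.

Suppose the masses are at most $\omega+o(1)$ and $\tilde u_i\to U_o$. By Fatou's lemma the masses tend to $\omega$, $\tilde u_i^n\to U_o^n$ in $L^1_{\rm loc}$, and
$$\lim_{T\to\infty}\limsup_i\int_{\{d(\cdot,z_i)>T\rho_i\}}u_i^n=0.\tag{3.3}$$
In words, a bubble takes all the mass.

Let $\mathcal N$ be a family of closed connected $n$-manifolds with uniformly bounded geometry and $Q\ge Q_0>0$. We will take either a single manifold, or the products $F\times Y$ for all large $R$. Let $\mathcal S(N)$ be the set of subsolutions on $N$ of mass at most $\omega$. Each is bounded, by (3.2).

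**Lemma 3.2.** *There are $\kappa\in(0,\omega)$ and $\Lambda,C,\sigma>0$, depending only on $\mathcal N$, such that the following hold for $N\in\mathcal N$. Put $\mu=e^{-2n}\kappa/8$.*

**(a)** *Every nonzero $u\in\mathcal S(N)$ has mass at least $\kappa$ in some unit ball.*

**(b)** *If $u_i\in\mathcal S(N_i)$, $N_i\in\mathcal N$, and $\rho_i=1/\sup u_i\to0$, then for suitable $z_i$ the blow-ups at $(z_i,\rho_i)$ subconverge to a bubble.*

**(c)** *If $u\in\mathcal S(N)$ and $\sup u\ge\Lambda$, there is $z\in N$ such that the mass outside $B(z,1)$ is less than $\mu$, and $u\le Ce^{-\sigma d(\cdot,z)}$ outside $B(z,4)$.*

*Proof.* By (3.2) and Hölder's inequality, choose $\kappa\le\epsilon_0$ so small that mass below $\kappa$ on a unit ball forces $c_nu^2\le Q_0/2$ on the concentric ball of radius $1/2$. If this holds for every unit ball, (3.1) with $\chi=1$ gives $u=0$. This proves (a).

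For (b), choose $z_i$ so that $\sup u_i\ge1/(2\rho_i)$ on every ball about $z_i$. The blow-ups are bounded by 1, so (3.2) applies on a ball of fixed small radius. It bounds the integral of $\tilde u_i^{(n-2)/2}$ there from below. Any limit is therefore nonzero, and Lemma 3.1 applies.

The first assertion of (c) follows from (b) and (3.3). It implies $c_nu^2\le Q_0/2$ where $d:=d(\cdot,z)\ge2$. In (3.1) take $\chi=\chi_0e^{\sqrt{Q_0}\,d/2}$, where $\chi_0=0$ for $d\le2$ and $\chi_0=1$ for $d\ge3$. This gives
$$\frac{Q_0}4\int_{d\ge3}e^{\sqrt{Q_0}\,d}\varphi^2\le C\int_{2\le d\le3}\varphi^2\le C'.$$
Now (3.2) gives the pointwise decay. ∎

## 4. Limits of models

Fix $N\in\mathcal N$ and a thin set $Z$. For $p$ in an $\varepsilon$-model, regard $u_p$ as a function on $N$ by restricting it to $N_\varepsilon$ and extending by zero. Balls and integrals on $N$ refer to $h$. The mass of $u_p$ on $N$ is at most $(1+C\varepsilon)\omega$.

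**Lemma 4.1.** *Let $p_i$ be points of $\varepsilon_i$-models, with $\varepsilon_i\to0$. Then a subsequence of $u_{p_i}$ converges almost everywhere to some $u\in\mathcal S(N)$.*

*Consequently, given $\delta>0$, if $\varepsilon$ is small enough then for every point $p$ of every $\varepsilon$-model there is $v\in\mathcal S(N)$ with*
$$\mathrm{Vol}\{|u_p-v|>\delta\}<\delta.\tag{4.1}$$

*Proof.* Compactness gives a limiting subsolution $u$ on $N\setminus Z$ of mass at most $\omega$. Take cutoffs $\chi_s$ that vanish near $Z$, equal 1 outside its $s$-neighbourhood $Z_s$, and satisfy $|\nabla^j\chi_s|\le Cs^{-j}$ for $j\le2$.

Test the distributional inequality against $\chi_s\psi$, with $\psi\ge0$ smooth on $N$. The terms containing derivatives of $\chi_s$ are bounded by
$$Cs^{-2}\int_{Z_s}\varphi\le Cs^{-2}\,\mathrm{Vol}(Z_s)^{\frac{n+2}{2n}}\Big(\int_{Z_s}u^n\Big)^{\frac{n-2}{2n}} .$$
This tends to zero because $Z$ is thin. So the inequality holds distributionally on $N$.

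It remains to see that $\varphi\in H^1(N)$. Put $f=c_nu^2\varphi\in L^{2n/(n+2)}$. Since $Q>0$, we have $-\Delta e^{t\Delta}\varphi\le e^{t\Delta}f$. Multiplying by $e^{t\Delta}\varphi\ge0$ gives
$$\int|\nabla e^{t\Delta}\varphi|^2\le\|f\|_{2n/(n+2)}\|\varphi\|_{2n/(n-2)} .$$
Let $t\to0$. Finally, (4.1) follows by contradiction. ∎

A general element of $\mathcal S(N)$ could be large in two distant places. The next lemma shows that limits of the functions $u_p$ cannot.

**Lemma 4.2.** *For each $\eta>0$ there is $D(\eta)$, depending only on $\eta$ and $\mathcal N$, such that for every limit $u$ in Lemma 4.1, the set $\{u>\eta\}$ has diameter at most $D(\eta)$ after removal of a null set.*

*Proof.* Assume the set has positive measure. Pass to a subsequence for which the measures $u_{p_i}^ndv_h$ converge weakly. Choose $y\notin Z$ that is not an atom of the limit measure and satisfies $u_{p_i}(y)\to u(y)>\eta$.

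Fix $s>0$, and let $q_i$ be the point at distance $s$ along a ray from $p_i$ to $y$. Along a subsequence $u_{q_i}\to u'\in\mathcal S(N)$. By Proposition 2.1(a), $u'\ge e^{-s}u$. By Proposition 2.1(b), $u_{q_i}(y)\ge e^s\eta$ for large $i$.

Since $u_{q_i}\le e^su_{p_i}$ and $y$ is not an atom, (3.2) applies to $u_{q_i}$ on a fixed small ball $B(y,\rho)$ for large $i$. Passing to the limit,
$$(e^s\eta)^{\frac{n-2}2}\le C_0\rho^{-n}\int_{B(y,\rho)}(u')^{\frac{n-2}2}\le C(\sup u')^{\frac{n-2}2},$$
where $C$ depends only on $\mathcal N$. Choose $s=s(\eta)$ so that this forces $\sup u'\ge\Lambda$.

By Lemma 3.2(c), the set $\{u'>e^{-s}\eta\}$ lies, up to a null set, in a ball whose radius depends only on $\eta$ and $\mathcal N$. This set contains $\{u>\eta\}$. ∎

## 5. Construction of the hypersurface

Let $X$ be an $\varepsilon$-model and let $r>0$. Define the truncated masses
$$A(p)=\int_N\min(u_p,1/r)^n,\qquad m(p,z)=\int_{B(z,1)}\min(u_p,1/r)^n .$$
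By Proposition 2.1(a), moving $p$ a distance at most 1 changes each by a factor of at most $e^n$. By Proposition 2.1(c) and dominated convergence, $A(p)\to0$ as $p\to\partial X$.

Fix a smooth function $k\ge0$ supported in $[0,1)$ and equal to 1 near 0. For a locally bounded Borel function $f$ on $X$, or on $\mathbb H$, put
$$\bar f(p)=\frac{\int k(d(p,q))f(q)\,dq}{\int k(d(p,q))\,dq}.$$
This function is continuous, and it is smooth where the injectivity radius exceeds 1. Set
$$a=e^{-n}\kappa/2,\qquad W=\{\bar A\ge a\},\qquad\Sigma=\{\bar A=a\}.$$
Since $e^{-n}A\le\bar A\le e^nA$, the sets $W$ and $\Sigma$ are compact, and
$$A\ge4\mu\ \text{ on }W,\qquad A\le\kappa/2\ \text{ on }\Sigma.\tag{5.1}$$

For $q\in X$, choose $\zeta(q)\in N$ so that $\int_{B(\zeta(q),r)}u_q^n$ is within $r$ of its supremum over all centres. Taking the first such point in a fixed dense sequence makes $\zeta$ Borel. Embed $N$ in a Euclidean space, and let $\Pi$ be the projection of a tubular neighbourhood onto $N$. Put $\pi=\Pi\circ\bar\zeta$ wherever this is defined.

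**Proposition 5.1.** *For every sufficiently small $r$, and all $\varepsilon$ sufficiently small depending on $r$, every $\varepsilon$-model has these properties:*

- *$\bar A$ is smooth near $\Sigma$, and $a$ is a regular value;*
- *$\pi:\Sigma\to N$ is a well-defined diffeomorphism;*
- *$m(p,\pi(p))\ge\mu$ for $p\in\Sigma$.*

This proves Theorem D(1).

*Proof.* Suppose not. Then there are $r_i\to0$ and counterexamples $X_i$ for which $\varepsilon_i\to0$ as fast as we like. Choose them so that (4.1) holds in $X_i$ with $\delta=r_i^{n+1}$. We write $A_i,\Sigma_i,\zeta_i,\pi_i$ for the objects above, and pass to subsequences freely.

Fix $y_0\in N\setminus Z$. A *frame* is a sequence $(z_i,\rho_i)$ of one of two kinds:

- $\rho_i=r_i$, with $z_i\in N$ arbitrary;
- $z_i=y_0$, with $0<\rho_i\le r_i$.

**Step 1.** *In any frame, and for any $q_i\in X_i$, the blow-ups $\tilde u_{q_i}$ subconverge to zero or to a bubble.*

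For a frame of the second kind, apply compactness and Lemma 3.1 directly. For one of the first kind, apply them to the approximants $v_i\in\mathcal S(N)$ from (4.1). By our choice of $\delta$, $\tilde u_{q_i}-\tilde v_i\to0$ in measure.

**Step 2.** *Suppose $\tilde u_{p_i}\to U_o$ in some frame. Then $(X_i,p_i)$ subconverges smoothly to $(\mathbb H,o)$. The identification can be chosen so that $q_i\to q\in\mathbb H$ implies $\tilde u_{q_i}\to U_q$.*

If $d(p_i,q_i)$ is bounded, Proposition 2.1(a) shows that every subsequential limit of $\tilde u_{q_i}$ is nonzero. It is therefore a bubble, and the mass of $u_{q_i}$ tends to $\omega$.

By Proposition 2.1(d), the volumes of balls centred within bounded distance of $p_i$, divided by the corresponding hyperbolic volumes, tend uniformly to 1. Anderson's theorem [An, §3] states that bounded Ricci curvature and almost Euclidean volumes of small balls give a lower bound on the harmonic radius. With the Einstein equation, this gives smooth subconvergence to a complete limit. The limit is $\mathbb H$, by the equality case of Bishop's inequality.

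Diagonalize over a countable dense subset of the limit. By Proposition 2.1(a) and (1.1), we obtain a 1-Lipschitz map $f:\mathbb H\to\mathbb H$ such that $q_i\to q$ implies $\tilde u_{q_i}\to U_{f(q)}$.

Suppose $d(f(q),f(q'))<d(q,q')-\eta$ for some $\eta>0$. Take $q_i\to q$ and $q_i'\to q'$, and let
$$E_i=\{u_{q_i'}<e^{d(q_i,q_i')-\eta}u_{q_i}\}.$$
By (1.1) and Fatou's lemma, $\liminf\int_{E_i}u_{q_i}^n\ge\omega$. But smooth convergence bounds the measures $|\Theta|$ in Proposition 2.1(e) away from zero. This is a contradiction.

So $f$ preserves distances, and is an isometry of $\mathbb H$. Compose the identification with $f$.

**Step 3.** *Let $P_i(\rho)$ be the set of $p\in X_i$ such that $u_p\ge1/(2\rho)$ on at least half the volume of $B(y_0,\rho)$. There is $K$ such that, for large $i$ and all $0<\rho\le r_i$,*
$$P_i(\rho)\ne\emptyset\quad\text{and}\quad\mathrm{diam}\,P_i(\rho)\le K.\tag{5.2}$$

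First fix a large $i$, and take $\rho$ much smaller than the collar width of $X_i$. The lower bound in Proposition 2.1(c) shows that the collar point $(\rho,y_0)$ lies in $P_i(\rho)$.

Conversely, let $p\in P_i(\rho)$. The upper bounds show that $p$ is in the collar, that $x_p\le4\rho$, and that $d_{\hat h}(y_p,y)\le26\sqrt{x_p\rho}$ on half of $B(y_0,\rho)$. Hence $x_p\ge c\rho$ and $d_{\hat h}(y_p,y_0)\le C\rho$, with $c$ and $C$ depending only on $n$. So for all sufficiently small $\rho$, (5.2) holds with a constant $K_0(n)$.

Let $P\subset\mathbb H$ be the bounded set of points $o$ such that $U_o\ge1/2$ on at least half of the unit ball. Fix $K>\max(K_0,\mathrm{diam}\,P)$.

If the claim fails for infinitely many $i$, repeated halving gives $\rho_i\le r_i$ such that (5.2) holds at $\rho_i/2$ and fails at $\rho_i$. Work in the frame $(y_0,\rho_i)$, and choose $p_i\in P_i(\rho_i/2)$. The blow-ups of $u_{p_i}$ have a nonzero limit, so Step 2 applies at $p_i$. Since $U_{(0,1)}\ge1$ on the unit ball, points converging to $(0,1)$ eventually lie in $P_i(\rho_i)$. So $P_i(\rho_i)$ is nonempty.

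Now take any $q_i\in P_i(\rho_i)$. Step 2 also applies at $q_i$. It gives points $q_i'$ at bounded distance from $q_i$ with $\tilde u_{q_i'}\to U_{(0,1/2)}$. This bubble is at least 2 on the ball of radius $1/2$. So eventually $q_i'\in P_i(\rho_i/2)$, and $d(q_i',p_i)\le K$.

Thus $q_i$ stays at bounded distance from $p_i$. In the limit based at $p_i$, it subconverges to a point of $P$. Applying this to pairs of points gives
$$\limsup_i\mathrm{diam}\,P_i(\rho_i)\le\mathrm{diam}\,P<K,$$
which contradicts the failure of (5.2) at $\rho_i$.

**Step 4.** *If $p_i\in\Sigma_i$, then in some frame $(z_i,r_i)$ the blow-ups $\tilde u_{p_i}$ subconverge to a bubble.*

Let $v_i$ be the approximants from (4.1). Then
$$\int_N\min(v_i,1/r_i)^n=A_i(p_i)+O(r_i).$$
By (5.1), this lies in $[3\mu,3\kappa/4]$ for large $i$. So $v_i\ne0$, and Lemma 3.2(a) forces $\sup v_i>1/r_i$.

By Lemma 3.2(b), the blow-ups of $v_i$ at some $(z_i,\rho_i)$, with $\rho_i<r_i$, subconverge to a bubble. If $\rho_i/r_i\to0$, then (3.3) gives $\int\min(v_i,1/r_i)^n\to0$, which is false. So we may assume that $\rho_i/r_i$ has a positive limit. The blow-ups of $v_i$ at $(z_i,r_i)$ then converge to a bubble, and so do those of $u_{p_i}$.

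**Step 5.** *For large $i$, the first and third assertions of the proposition hold, and $\pi_i:\Sigma_i\to N$ is a local diffeomorphism.*

Consider any limit as in Step 2, in a frame $(z_i,r_i)$. If $q_i\to(\xi,t)$, then by (3.3),
$$A_i(q_i)\to\alpha(t):=\int\min(U_{(\xi,t)},1)^n=\int\min(U_{(0,1)},t)^n .$$
Here $\alpha(0+)=0$ and $\alpha'(t)=nt^{n-1}\mathrm{Vol}\{U_{(0,1)}>t\}$. So $\alpha'>0$ for $t<2$, and $\alpha=\omega$ for $t\ge2$.

By the symmetries of $\mathbb H$, the function $\bar\alpha$ depends only on $t$, and is a fixed average of the functions $t\mapsto\alpha(\lambda t)$ with $e^{-1}\le\lambda\le e$. It therefore takes the value $a\in(0,\omega)$ at exactly one $t_0$, and $\bar\alpha'(t_0)>0$.

A bubble is strictly radially decreasing about $\xi$, so $\xi$ is the unique centre maximizing its mass in a unit ball. Together with (3.3), this gives $\zeta_i(q_i)\to\xi$ in the rescaled normal coordinates at $z_i$. By rotational symmetry, the coordinate function $\xi$ on $\mathbb H$ satisfies $\bar\xi=\xi$.

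These convergences hold for every convergent sequence $q_i$, so they are locally uniform. The averaging kernels converge smoothly. Hence, in the rescaled coordinates,
$$(\pi_i,\bar A_i)\longrightarrow(\xi,\bar\alpha(t))\quad\text{in }C^1_{\rm loc}(\mathbb H).\tag{5.3}$$
The limit map has invertible differential along $\{t=t_0\}$.

By Step 4, this applies to a subsequence of any sequence $p_i\in\Sigma_i$. So for large $i$, the map $(\pi_i,\bar A_i)$ is defined, smooth and of full rank near every point of $\Sigma_i$. Also $A_i(p_i)-m(p_i,\pi_i(p_i))\to0$ by (3.3), and (5.1) then gives the third assertion.

**Step 6.** *The map $\pi_i:\Sigma_i\to N$ has exactly one sheet.*

Choose $o_i\in P_i(r_i)$, using Step 3. Apply Step 2 and (5.3) at $o_i$ in the frame $(y_0,r_i)$. The limit map takes the value $(0,a)$ exactly once, with invertible differential. So for each sufficiently large $T$, and then for large $i$, the fibre $\Sigma_i\cap\pi_i^{-1}(y_0)$ has exactly one point in $B(o_i,T)$.

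Suppose the fibre has further points for infinitely many $i$. We may then choose such points $p_i$ with $d(p_i,o_i)\to\infty$. Step 4 gives a frame $(z_i,r_i)$ for $p_i$, and (5.3) gives $d(z_i,y_0)=O(r_i)$. So the blow-ups of $u_{p_i}$ also have a nonzero limit in the frame $(y_0,r_i)$.

By Step 2, there are points at bounded distance from $p_i$ whose blow-ups in this frame tend to $U_{(0,1)}$. They lie in $P_i(r_i)$, hence within distance $K$ of $o_i$. This contradicts $d(p_i,o_i)\to\infty$.

A local diffeomorphism from a closed manifold to the connected manifold $N$ is a covering. One fibre is a single point, so $\pi_i$ is a diffeomorphism. Thus $X_i$ is not a counterexample. ∎

## 6. Proof of Theorem D(2)

Let $\mathcal N$ be the family of products $F\times Y$ with $R$ large. The constants $\kappa,\mu,\Lambda$ and the function $D(\cdot)$ do not depend on $R$. Choose $\eta>0$, also independent of $R$, so that $\eta^n\mathrm{Vol}\,B(z,1)<e^{-n}\mu$ for all $z$. Put $D'=D(\eta)+3$.

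Fix $R$. Then fix $r<1/\Lambda$ small enough for Proposition 5.1. We claim that, for small $\varepsilon$, every $\varepsilon$-model satisfies:

- **(i)** for each $p\in W$ there is $z\in N$ with $m(p,z)\ge\mu$;
- **(ii)** for each $p\in X$, the set $E(p)=\{z:m(p,z)\ge e^{-n}\mu\}$ has diameter at most $D'$.

If either fails along a sequence $\varepsilon_i\to0$, take a limit $u$ by Lemma 4.1. Since $r$ is fixed, the truncated masses converge by bounded convergence.

For (i), we have $\int\min(u,1/r)^n\ge4\mu$ by (5.1). If $\sup u\le1/r$, Lemma 3.2(a) gives a unit ball of truncated mass at least $\kappa>\mu$. Otherwise Lemma 3.2(c) gives one of truncated mass at least $3\mu$. Either contradicts the failure of (i).

If (ii) fails, the limit gives two unit balls with centres at least $D'$ apart, each of truncated mass at least $e^{-n}\mu$. By the choice of $\eta$, both meet $\{u>\eta\}$ in positive measure. This contradicts Lemma 4.2, and the claim is proved.

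Cover $W$ by finitely many balls $B(p_j,1)$ with $p_j\in W$, and take a subordinate partition of unity $\lambda_j$. Choose $z_j$ for $p_j$ by (i). Fix a smooth embedding of $Y$ in Euclidean space, independent of $R$, and define
$$\Phi(p)=\sum_j\lambda_j(p)\,\mathrm{pr}_Y(z_j).$$
If $\lambda_j(p)>0$, then $z_j\in E(p)$. By (ii), the points being averaged lie within $CD'/R$ of one another, where $C$ depends only on the embedding. For $p\in\Sigma$ we also have $\pi(p)\in E(p)$, by Proposition 5.1.

So for $R\ge R_0$, the map $\Phi$ takes values in a tubular neighbourhood of $Y$. Projecting gives a map $W\to Y$. Its restriction to $\Sigma$ is uniformly close to $\mathrm{pr}_Y\circ\pi$, hence homotopic to it. Using this homotopy on a collar of $\Sigma$ gives the required extension. ∎

**Corollary 6.1.** *In Theorem D(2), suppose that $F$ is not a boundary; $Y$ may be a point. Then for $R\ge R_0$ and any thin $Z$, no $\varepsilon$-model exists when $\varepsilon$ is small.*

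*Proof.* Make the extension $W\to Y$ smooth without changing it on $\partial W$. The preimage of a regular value is a compact manifold with boundary $F$. ∎

## 7. Proofs of Theorems A, B and C

The manifolds $\mathbb{RP}^2$, $\mathbb{CP}^2$ and $\mathbb{HP}^2$ have odd Euler characteristic, so they are not boundaries.

### Theorem B

For the products, apply Corollary 6.1 with $Z=\emptyset$.

For the 4-manifolds, apply it with $N=\mathbb{CP}^2$ and $Z$ a point. The closure of $N_\varepsilon$ embeds in $M\#\mathbb{CP}^2$, and we extend its metric. If $M$ has positive scalar curvature, use the Gromov–Lawson connected sum [GL], which changes the two metrics only in arbitrarily small balls. ∎

### Theorem A(1)

Put $j=n-8$. Let $Y=S^j$ if $j\ge1$, and let $Y$ be a point if $j=0$. Take
$$N=\mathbb{HP}^2\times Y,\qquad Z=\mathbb{HP}^1\times Y .$$
The set $Z$ has codimension 4, so it is thin. Fix $R$ and $\varepsilon$ as in Corollary 6.1.

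The closure of $N_\varepsilon$ is diffeomorphic to $D^8\times Y$, which embeds in the interior of $D^n$. Extend its metric to $D^n$, and let $\mathcal U$ be a small $C^2$ neighbourhood of the extension. Any filling of a conformal manifold containing a member of $\mathcal U$ would be an $\varepsilon$-model, for a suitable representative $\hat h$. ∎

### Theorem A(2)

Keep $N$, $R$ and $\varepsilon$. It suffices to find, in each component, a class containing a conformal copy of $\overline{N_\varepsilon}$. We begin with the round component on $S^n$.

Split the unit round metric of $S^7$ as $g_V+g_H$, vertical and horizontal for the Hopf fibration over $S^4$. On $\mathbb{HP}^2\setminus\mathbb{HP}^1$ the standard metric is
$$ds^2+\sin^2s\cos^2s\,g_V+\sin^2s\,g_H,\qquad0\le s<\pi/2 .$$
View $S^n$ as $[0,L]\times S^7\times S^j$, with $S^7$ collapsed at $0$ and $S^j$ collapsed at $L$. Consider the metrics
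$$ds^2+f_1^2g_V+f_2^2g_H+f_3^2g_{S^j},\tag{7.1}$$
omitting the last term if $j=0$. Take $L$ large and impose these conditions:

- $f_1$ and $f_2$ are smooth, odd at $0$, and have derivative 1 there;
- $0<f_1\le f_2$ for $s>0$, $|f_1'|\le1$, $|f_2'|\le1$, and $f_1=f_2=1$ on $[10,L]$;
- $f_3$ is smooth and concave, equals $R$ on $[0,10]$, and is odd about $L$ with $f_3'(L)=-1$.

These conditions make (7.1) a smooth metric on $S^n$. They can be met with $f_1=\sin s\cos s$ and $f_2=\sin s$ on $[0,\pi/2-\varepsilon]$. With that choice, (7.1) contains $\overline{N_\varepsilon}$ isometrically.

*Every such metric is Yamabe-positive.* For $s\ge10$ it is the product of the unit $S^7$ with a nonnegatively curved metric, so $\mathrm{Scal}\ge42$.

For $s\le10$, let $S$, $\mathrm{II}$ and $H$ be the scalar curvature, second fundamental form and mean curvature of the slices. Then $\mathrm{Scal}=S-2H'-H^2-|\mathrm{II}|^2$. Integrate by parts in $s$. The boundary terms vanish, because $H(10)=0$ and the slice volume is $O(s^7)$ at $0$. For every smooth $\psi$ we obtain
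$$\int_{s\le10}\big(4\psi_s^2+\mathrm{Scal}\,\psi^2\big)=\int_{s\le10}\Big((2\psi_s+H\psi)^2+(S-|\mathrm{II}|^2)\psi^2\Big).$$
By O'Neill's formula and our conditions,
$$S\ge\frac6{f_1^2}+\frac{48}{f_2^2}-\frac{12f_1^2}{f_2^4}\ge\frac6{f_1^2}+\frac{36}{f_2^2}>\frac{3f_1'^2}{f_1^2}+\frac{4f_2'^2}{f_2^2}=|\mathrm{II}|^2 .$$
Since $4(n-1)/(n-2)>4$, the conformal Laplacian is positive definite.

*It lies in the round component.* The conditions on $(f_1,f_2)$ are convex. Deform this pair linearly to an admissible pair $(f,f)$, with $f$ concave and equal to $\sin s$ near $0$. Then deform $(f,f_3)$ linearly to
$$\big(\lambda\sin(s/\lambda),\ \lambda\cos(s/\lambda)\big),\qquad\lambda=2L/\pi,$$
which gives a round metric.

During the second deformation the metric is a doubly warped product. Both functions are concave, with $0\le f'\le1$ and $-1\le f_3'\le0$. Its coordinate sectional curvatures are among
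$$-\frac{f''}f,\quad-\frac{f_3''}{f_3},\quad\frac{1-f'^2}{f^2},\quad\frac{1-f_3'^2}{f_3^2},\quad-\frac{f'f_3'}{ff_3}.$$
These are nonnegative, and the third is positive. This proves the assertion for the round component.

*The general case.* Let $(M,h_0)$ have positive scalar curvature. Using first eigenfunctions of the conformal Laplacian, represent the path above by metrics of positive scalar curvature. Form the connected sum with $(M,h_0)$ at a point of $S^n$ outside $\overline{N_\varepsilon}$.

The Gromov–Lawson construction works continuously in compact families and changes metrics only in arbitrarily small balls. Summing with a round sphere preserves the isotopy class of a metric of positive scalar curvature; see [GL, EF, Wa]. We obtain a Yamabe-positive path from $[h_0]$ to a class containing $\overline{N_\varepsilon}$. ∎

### Theorem C

It suffices to find $N$ of positive scalar curvature with $p_1(N)\ne0$, and a thin $Z$ such that every $\overline{N_\varepsilon}$ embeds in $S^n$. Extend the metric to $S^n$ and take nearby classes. By Theorem D(1), any filling contains $N$ as a two-sided hypersurface. Hence $p_1(X)|_N=p_1(N)\ne0$.

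For $n\ge6$, take a rank-three bundle $E\to S^4$ with $p_1(E)\ne0$. Let $N$ be the sphere bundle of $E\oplus\mathbb R^{n-6}$. A connection metric with small round fibres has positive scalar curvature. The Gysin sequence shows that $H^4(S^4)\to H^4(N)$ is injective, so $p_1(N)\neq0$.

Let $Z$ be a fibre, which has codimension 4. Surgery on $Z$ gives $\partial(D^4\times D^{n-3})=S^n$. By [GL], this surgery can be done with positive scalar curvature without changing $\overline{N_\varepsilon}$.

For $n=5$, let $N=S^5/\mathbb Z_5$, with the scalar action on $\mathbb C^3$. It is spin, and $p_1(N)=3c^2\ne0$ in $H^4(N)\cong\mathbb Z_5$, where $c$ is the standard generator of $H^2(N)$. Let $Z$ be the 2-skeleton of a smooth triangulation. It is thin because $3\ge20/7$.

Every compact subset of $N\setminus Z$ can be isotoped into any neighbourhood of the dual 2-skeleton. A regular neighbourhood of that skeleton is parallelizable, so it immerses in $\mathbb R^5$ by Hirsch's theorem. Since $2+2<5$, a small perturbation makes the immersion injective on the skeleton, and hence an embedding near it. ∎

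**Remark.** We do not decide whether $S^n$ carries an unfillable class for $3\le n\le7$, or whether some orientable 3-manifold does.
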